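\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[authoryear,square]{natbib}

\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\ID}{\mathbb{D}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\law}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dlp}{d_{\mathrm{LP}}}
\newcommand{\dbw}{d_{\mathrm{BW}}}
\newcommand{\op}{\mathrm{op}}
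\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{\bf\large ZERO-FREE REGIONS, SMOOTHING AND THE\\ KOML\'OS--MAJOR--TUSN\'ADY APPROXIMATION}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stein's method gives Gaussian process approximations under many kinds of dependence, but the rates that it has produced in the uniform norm are far from the rate $n^{-1/2}\log n$ of Koml\'os, Major and Tusn\'ady. We prove that their exponential inequality holds, with no loss in order, for a large class of dependent random vectors. There are two hypotheses. The Laplace transform has no zeros in a polydisc, on which the second derivative of its logarithm is bounded; and the coordinates are independent, and retain some variance, given a suitable $\sigma$-field. Neither hypothesis refers to the order of summation, to stationarity or to mixing. Examples include Ising ferromagnets in a positive field at every temperature, the hard-core model on bounded degree graphs below the uniqueness threshold, determinantal processes, and combinatorial sums. For bounded non-degenerate summands, the L\'evy--Prokhorov and bounded Wasserstein distances to the Gaussian process are of exact order $n^{-1/2}\log n$. The proof uses a new smoothing lemma in place of quantile transformations.
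\end{abstract}

\section{Introduction}

Let $X=(X_1,\dots,X_n)$ be a random vector with finite second moments, and let $Z$ be Gaussian with the same mean and covariance matrix. A quantitative functional central limit theorem compares the laws of the processes
\[
 S_X(t):=n^{-1/2}\sum_{i\le nt}(X_i-\E X_i)\quad\text{and}\quad S_Z(t):=n^{-1/2}\sum_{i\le nt}(Z_i-\E Z_i),\qquad 0\le t\le1 .
\]
If the comparison is to say anything about maxima or boundary crossings, it has to be made in a metric based on the uniform norm. The usual choices are the L\'evy--Prokhorov distance
\[
 \dlp(S_X,S_Z):=\inf\bigl\{\theta>0\colon \IP(S_X\in K)\le \IP(S_Z\in K^\theta)+\theta\ \text{ for all closed }K\bigr\},
\]
where $K^\theta$ is the closed $\theta$-neighbourhood of $K$, and the bounded Wasserstein distance $\dbw(S_X,S_Z)$, which is the supremum of $|\E h(S_X)-\E h(S_Z)|$ over all $1$-Lipschitz functionals $h$ bounded by~$1$. For i.i.d.\ summands with an exponential moment, both are $O(n^{-1/2}\log n)$, by the theorem of Koml\'os, Major and Tusn\'ady (KMT) \citep{KMT}.

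Stein's method \citep{Stein}, extended to processes in \citep{Barbour90}, does not need independence. It typically gives errors of order about $n^{-1/2}$, but only for smooth functionals. \citet{BRZ} proved a smoothing inequality that turns such estimates into bounds on $\dlp$ and $\dbw$. Their inequality applies to any dependence structure. However, even for i.i.d.\ summands with all moments, it yields only the rates $n^{-1/20+a}$ and $n^{-1/14+a}$, for any $a>0$. This leaves open whether the KMT rate can be reached for the dependent systems at which Stein's method is aimed, where the dependence need have nothing to do with the order of summation.

In this article, we prove the KMT inequality for such systems under two conditions, which are stated in Section~\ref{sec:main}. The first is the classical criterion of Lee and Yang for the absence of a phase transition: the Laplace transform should not vanish near the origin. The second is a form of the conditional independence that is commonly used to prove local limit theorems. As one consequence, take an Ising ferromagnet on any graph of bounded degree, at any temperature and in any positive field, and add up its $n$ spins in any order. Then all the partial sums can be matched by those of a Gaussian vector to within $O(\log n)$, and no better order is possible.

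\subsection{Related approaches to strong approximation}

The KMT theorem was extended to independent summands with different distributions in \citep{Sakhanenko}. For dependent sequences, \citet{BLW} obtained the optimal rate under polynomial moments for causal functions of i.i.d.\ variables, and \citet{MR} obtained the logarithmic rate for bounded functionals of geometrically ergodic Markov chains. Both arguments use the decay of dependence in time to reduce the problem to independent blocks. For random fields on a lattice, the known errors are powers of the volume; see \citep{BM}, \citep{Balan} and, most recently, \citep{BK}. The last of these papers also shows that approximation by white noise can entail a polynomial error, even for a Gaussian field. For this reason, as in \citep{BJ}, we approximate by the Gaussian process that has the same covariance as the original one.

Within Stein's method, \citet{Chatterjee} proved the KMT theorem for the simple random walk, and \citet{BG} extended his argument to certain finitely supported i.i.d.\ steps with vanishing third moment. Bounds for smooth functionals under dependence are given in \citep{BJ} and \citep{DK}, among others. For Lipschitz functionals, a discretization argument gives rates up to about $n^{-1/6}$ in Donsker's theorem \citep{CD}, and it has been extended to $\phi$-mixing sequences in \citep{CKD}.

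That zero-free regions imply central limit theorems goes back to \citep{IS}. Quantitative versions can be found in \citep{LPRS}, \citep{MS} and \citep{DGTT}. Our first condition is modelled on that of \citet{Zaitsev}, who assumed analyticity of the cumulant generating function on a Euclidean ball, and obtained a bound on the Prokhorov distance that grows as the square of the dimension. These results concern a single statistic, or a vector of low dimension, whereas here $n$ partial sums have to be controlled together.

Our proof borrows several ideas. The expansion of the Stein operator in cumulants is from \citep{Barbour86}. Bounding a transport distance by the velocity of the Ornstein--Uhlenbeck flow is due to \citep{OV}; it was combined with Stein's method in \citep{LNP}, and with Hermite expansions of all orders in \citep{Bonis}. Dyadic decomposition is the basis of \citep{KMT}. Conditional independence was used to obtain smoothness for Gibbs measures in \citep{DT}, and Lemma~\ref{lem:zeros} is in the spirit of \citep{CLV}.

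\subsection{Zero-free Laplace transforms}\label{sec:main}

For $z,w\in\IC^n$, write $\ip zw:=\sum_iz_iw_i$, without conjugation, and let $|z|$ and $\|z\|_\infty$ be the Euclidean and maximum norms. In any dimension, let $\ID_r:=\{z\colon\|z\|_\infty<r\}$, and let
\[
 \|x\|_*:=\max_k|x_1+\dots+x_k| .
\]
We say that the cumulant generating function of $X$ \emph{exists on} $\ID_r$ if $\E e^{\ip zX}$ is absolutely convergent and non-zero there. It is then the analytic logarithm of $\E e^{\ip zX}$ that vanishes at~$0$. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line.

Fix $0<\delta\le1\le A$ and $v_1,\dots,v_n\in[0,1]$. The conditions on $X$ are as follows.

\begin{itemize}
\item[\bf(Z)] The cumulant generating function $\phi$ of $X$ exists on $\ID_\delta$, and
\[
 \bigl|\ip u{\nabla^2\phi(z)u}\bigr|\le A\sum_{i=1}^nv_iu_i^2\qquad\text{for all }z\in\ID_\delta,\ u\in\R^n .
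\]
\item[\bf(C)] There is a $\sigma$-field $\cG$, given which $X_1,\dots,X_n$ are independent. Their conditional variances $s_i:=\Var(X_i\mid\cG)$ satisfy
\begin{equation}\label{eq:C1}
 \E\exp\Bigl(-\sum_{i\in I}s_i\Bigr)\le\exp\Bigl(-\sum_{i\in I}v_i\Bigr)\qquad\text{for all }I\subseteq\{1,\dots,n\}.
\end{equation}
Almost surely, their conditional cumulant generating functions $\kappa_i$ exist on $\{|z|<\delta\}$, and satisfy there
\begin{equation}\label{eq:C2}
 |\kappa_i''(z)|\le As_i .
\end{equation}
\end{itemize}

The following theorem is the main result of the paper.

\begin{theorem}\label{thm:main}
Suppose that $X$ satisfies {\rm(Z)} and {\rm(C)}. Then $X$ can be constructed on the same probability space as a Gaussian vector $Z$ with the same mean and covariance matrix, in such a way that
\begin{equation}\label{eq:main}
 \E\exp\Bigl\{\frac{c\,\delta}{A^2}\,\max_{1\le k\le n}\Bigl|\sum_{i=1}^k(X_i-Z_i)\Bigr|\Bigr\}\le 9\sqrt{An}.
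\end{equation}
In particular, $\IP\bigl(\|X-Z\|_*>CA^2\delta^{-1}(\log(2An)+x)\bigr)\le e^{-x}$ for all $x\ge0$.
\end{theorem}

\begin{remark}\label{rem:main}
(i) For i.i.d.\ summands with unit variance and an exponential moment, the conditions hold with $\cG$ trivial and $v_i=1$, and \eqref{eq:main} is the KMT theorem for partial sums. That theorem is not used in the proof.

\smallskip\noindent
(ii) If $|X_i|\le1$, then \eqref{eq:C2} is automatic when $\delta\le1/8$ and $A\ge6$. Indeed, if $W$ is centred, $|W|\le2$ and $|z|<1/8$, then $|e^{zW}-1|\le1/3$, so that $|(\log\E e^{zW})''|\le2\E W^2+4(\E|W|)^2$.

\smallskip\noindent
(iii) Both conditions are preserved when the coordinates are permuted. They are also preserved when $X_i$ is replaced by $a_iX_i$ and $v_i$ by $a_i^2v_i$, for any $a_i\in[-1,1]$. For \eqref{eq:C1}, this is because $y\mapsto\log\E\exp(-\sum y_i(s_i-v_i))$ is convex on $[0,1]^n$, and non-positive at the vertices. Thus the theorem allows arbitrary orderings and bounded weights.

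\smallskip\noindent
(iv) Condition (C) does not reduce the problem to the independent case. The conditional means and variances typically have partial sums with fluctuations of order $\sqrt n$, and no dependence structure is specified for them. In the other direction, (Z) alone is not enough: Appendix~\ref{app} gives an example in which the error is at least of order $n^{1/6}$. We do not know whether (C) can be weakened to $\Cov(X)\ge\diag(v_i)$ without changing the order in \eqref{eq:main}.
\end{remark}

The theorem determines the order of both of the distances considered in \citep{BRZ}.

\begin{corollary}\label{cor:LP}
Under {\rm(Z)} and {\rm(C)},
\[
 \max\bigl\{\dlp(S_X,S_Z),\,\dbw(S_X,S_Z)\bigr\}\le\frac{CA^2}{\delta}\,\frac{\log(2An)}{\sqrt n}.
\]
If also $|X_i|\le1$ and $v_i\ge v>0$ for all $i$, then both distances are at least $c\,v\,n^{-1/2}\log n$, provided that $n$ exceeds a constant depending only on $v$.
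\end{corollary}

The next two lemmas are used to check the conditions. In both, $\sigma_1,\dots,\sigma_n$ are random elements of a finite set, and $X_i=f_i(\sigma_i)$ for real functions $f_i$ bounded by~$1$. The first shows that the bound in (Z) then follows from the absence of zeros alone.

\begin{lemma}\label{lem:zeros}
Suppose that, for some $\delta_0\in(0,1]$,
\begin{equation}\label{eq:zeros}
 \E\prod_{i=1}^nw_i(\sigma_i)\ne0\quad\text{for all complex functions $w_i$ such that }\max_{i,x}|w_i(x)-1|\le\delta_0 .
\end{equation}
Then, for any $v\in(0,1]$, condition {\rm(Z)} holds with $\delta=\delta_0/8$, $v_i=v$ and $A=24/(v\delta_0^2)$.
\end{lemma}

We call $\sigma$ a \emph{Markov random field} on a graph with vertices $1,\dots,n$ if, for any set of pairwise non-adjacent vertices, the spins in the set are independent given all the other spins, and the conditional law of each depends only on the spins of its neighbours.

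\begin{lemma}\label{lem:markov}
Let $\sigma$ be a Markov random field on a graph of maximal degree at most $\Delta$, and put $t_i:=\Var(X_i\mid\sigma_j,\,j\ne i)$. Suppose that, for each $i$, the conditional expectation of $t_i$, given the spins at distance at least $2$ from $i$, is at least $q>0$. Then {\rm(C)} holds with $\delta=1/8$, $A=6$ and $v_i=2^{-\Delta-2}q/(\Delta^2+1)$.
\end{lemma}

\begin{example}[Ising ferromagnets]
Let $X=\sigma\in\{-1,1\}^n$ have probabilities proportional to $\exp(\frac12\ip\sigma{\Lambda\sigma}+\ip h\sigma)$, where $\Lambda$ is symmetric and
\[
 \Lambda_{ij}\ge0,\qquad\max_i\sum_j\Lambda_{ij}\le\beta,\qquad0<h_-\le h_i\le h_+ .
\]
Here $\beta>0$ is arbitrary, as is the range of the interaction. The Lee--Yang theorem \citep{LY} states that the partition function does not vanish when all the fields have positive real part. This gives \eqref{eq:zeros} with $\delta_0=\frac12\tanh h_-$.

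For (C), we use the Hubbard--Stratonovich transformation. Let $\Gamma:=\Lambda+\beta\,\Id$, so that $0\le\Gamma\le2\beta\,\Id$. Let $G$ be an independent standard Gaussian vector, let $g:=\Gamma^{1/2}G$, and let $\cG$ be generated by $\Gamma^{1/2}\sigma+G$. By Bayes' formula, the spins are independent given $\cG$, with fields $h+\Gamma\sigma+g$. Hence
\[
 s_i=\cosh^{-2}\bigl(h_i+(\Gamma\sigma)_i+g_i\bigr)\ge a\Bigl(1-\frac{g_i^2}{8\beta}\Bigr),\qquad a:=\cosh^{-2}\bigl(h_++2\beta+\sqrt{8\beta}\bigr).
\]
The left side of \eqref{eq:C1} is thus at most $e^{-a|I|}(1-a/2)^{-|I|/2}\le e^{-a|I|/2}$. So Theorem~\ref{thm:main} and both parts of Corollary~\ref{cor:LP} apply, with constants that depend only on $\beta$, $h_-$ and $h_+$.
\end{example}

\begin{example}[The hard-core model]
Let $X=\sigma$ be the indicator of a random independent set in a graph of maximal degree at most $\Delta$, where $\Delta\ge3$ and a set of size $k$ has probability proportional to $\mu^k$. Suppose that $0<\mu<(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$. \citet[Section~4]{PR} show that there is a complex neighbourhood of $[0,\mu]$, depending only on $\mu$ and $\Delta$, such that the multivariate independence polynomial is non-zero whenever all of its variables lie in that neighbourhood. This gives \eqref{eq:zeros}. Furthermore, $t_i=\mu/(1+\mu)^2$ if no neighbour of $i$ is occupied, and so Lemma~\ref{lem:markov} applies with $q=\mu(1+\mu)^{-\Delta-2}$. The distances are again of exact order $n^{-1/2}\log n$, uniformly in the graph and in the order of its vertices.
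\end{example}

\begin{example}[Determinantal processes]
Let $X\in\{0,1\}^n$ be determinantal, with a Hermitian kernel $0\le\mathsf K\le\rho\,\Id$, where $0<\rho<1$. No decay of the kernel is assumed. With $W:=\diag(e^{z_i})$ and $U:=\diag(u_i)$, the Laplace transform is the determinant of $T:=\Id+\mathsf K^{1/2}(W-\Id)\mathsf K^{1/2}$. On $\ID_{1/8}$, we have $\|W\|_\op\le4/3$ and $\|T^{-1}\|_\op\le3/2$, so that
\[
 \bigl|\ip u{\nabla^2\phi(z)u}\bigr|=\Bigl|\tr\bigl(T^{-1}\mathsf K^{1/2}UWU\mathsf K^{1/2}\bigr)-\tr\bigl\{(T^{-1}\mathsf K^{1/2}WU\mathsf K^{1/2})^2\bigr\}\Bigr|\le6\sum_i\mathsf K_{ii}u_i^2 .
\]
Now $X$ can be obtained from a determinantal vector $X'$ with kernel $\mathsf K/\rho$ by keeping each point independently with probability $\rho$. Take $\cG$ to be generated by $X'$. Then $s_i=\rho(1-\rho)X_i'$ and, writing $\mathsf K_I$ for the restriction of $\mathsf K$ to $I$, the left side of \eqref{eq:C1} is
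\[
 \det\bigl(\Id-(1-e^{-\rho(1-\rho)})\mathsf K_I/\rho\bigr)\le\exp\bigl(-\tfrac12(1-\rho)\tr\mathsf K_I\bigr).
\]
Thus Theorem~\ref{thm:main} applies with $\delta=1/8$, $v_i=\frac12(1-\rho)\mathsf K_{ii}$ and $A=12/(1-\rho)$.
\end{example}

\begin{example}[Combinatorial sums]
Let $\pi$ be a uniform random permutation of $\{1,\dots,N\}$, and let $X_i:=a_{i\pi(i)}$ for $i\le n$, where $n\le N/2$. Suppose that $|a_{ij}|\le1$, and that $\Var X_i\ge q>0$ for each $i$. \citet{Barvinok} proved that there is an absolute constant $\delta_0>0$ such that a complex matrix whose entries are all within $\delta_0$ of $1$ has non-zero permanent. This gives \eqref{eq:zeros} for $\sigma_i=\pi(i)$.

Let $\cG$ be generated by the unordered pairs $\{\pi(i),\pi(n+i)\}$, $i\le n$. The $X_i$ are then conditionally independent, with $s_i=\frac14(a_{i\pi(i)}-a_{i\pi(n+i)})^2\le1$. Since $\sum_{j,k}\frac14(a_{ij}-a_{ik})^2\ge qN^2/2$, the conditional mean of $s_i$, given any $qN/8$ or fewer of the other values of $\pi$, is at least $q/4$. Revealing $\lceil q|I|/16\rceil$ of the pairs indexed by $I$ in turn, and using $e^{-s}\le1-s/2$ on $[0,1]$, we obtain \eqref{eq:C1} with $v_i=q^2/128$. Hence the process studied in \citep{BJ} satisfies the KMT inequality on either half of its time interval. The argument does not cover the two halves simultaneously.
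\end{example}

We now describe the smoothing on which the proof is based. To make use of (Z), one would like to discard all frequencies outside a small cube. Adding independent Gaussian noise to the coordinates has nearly this effect, but it moves the partial sums by order $\sqrt n$. The lemma below shows that, under conditional independence, the same effect can be had at a logarithmic cost.

Write $\hat g(\xi):=\int e^{\iu\ip\xi x}g(dx)$ for the Fourier transform. Fix a smooth even function $\chi\colon\R\to[0,1]$ that equals $1$ on $[-\frac14,\frac14]$ and vanishes outside $(-\frac12,\frac12)$, and let $\omega$ be the real, even Schwartz function with $\hat\omega=\chi$. By the Cauchy--Schwarz inequality and Plancherel's theorem, functions on $\R$ satisfy
\begin{equation}\label{eq:L1}
 \|g\|_1\le C\bigl(\|\hat g\|_2+\|\hat g'\|_2\bigr);\qquad\text{in particular,}\quad\|\omega^{(k)}\|_1\le C(k+1)2^{-k}.
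\end{equation}
Let $C_b^\infty$ be the class of real functions on $\R^D$ that are bounded together with each of their derivatives, and define $\Pi F:=F*\omega^{\otimes D}$. If $b(z)=\sum_\alpha b_\alpha z^\alpha$ is bounded and analytic on $\ID_1$, put
\[
 b(\partial)\Pi F:=\sum_\alpha b_\alpha\partial^\alpha\Pi F\qquad\text{and}\qquad b^{[m]}(z):=\sum_{|\alpha|\le m}b_\alpha z^\alpha .
\]
The first series converges uniformly, by \eqref{eq:L1}.

We say that random vectors $Y$ and $Y'$ are \emph{$(\theta,\eta)$-close} if they can be coupled in such a way that $\IP(\|Y-Y'\|_*>\theta)\le\eta$. By Strassen's theorem \citep{Strassen}, this is equivalent to requiring that $\IP(Y\in K)\le\IP(Y'\in K^\theta)+\eta$ for all closed $K$, where neighbourhoods are from now on taken in the norm $\|\cdot\|_*$. Along a chain of such relations, both parameters add.

\begin{lemma}\label{lem:smooth}
There are absolute constants $c_0,C_0>0$ with the following property. Let $m$ be a positive integer such that $\eta:=C_0De^{-c_0m}\le1$, and let $\lambda:=16m$. Suppose that the coordinates of $Y\in\R^D$ are independent given $\cG$, that their conditional cumulant generating functions $\kappa_a$ exist on $\{|z|<2\}$, and that, with $s_a$ denoting their conditional variances,
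\begin{gather}
 |\kappa_a''(z)-s_a|\le s_a/20\qquad\text{for }|z|<2,\ 1\le a\le D;\label{eq:S1}\\
 \IP(s_a<2\lambda\text{ for all }a\in S)\le e^{-m|S|}\qquad\text{for all }S\subseteq\{1,\dots,D\}.\label{eq:S2}
\end{gather}
Then there is a random vector $Y^\circ=Y'+\sqrt\lambda\,G$, where $G$ is standard Gaussian and independent of $Y'$, such that
\begin{itemize}
\item[\rm(i)] $Y$ and $Y^\circ$ are $(C_0m,\eta)$-close;
\item[\rm(ii)] for all $F\in C_b^\infty$ and all bounded analytic functions $b$ on $\ID_1$,
\[
 \bigl|\E[b(\partial)\Pi F(Y)]-\E[b^{[m]}(\partial)F(Y^\circ)]\bigr|\le\eta\,\sup_{\ID_1}|b|\,\sup_{\R^D}|F| .
\]
\end{itemize}
\end{lemma}

We apply the lemma to the sums of $X$ over blocks with variance of order $\log n$. Along the Ornstein--Uhlenbeck interpolation between these sums and their Gaussian counterparts, the expectation of $\Pi F$ satisfies an exact equation involving all the cumulants of order three and higher. Part (ii) truncates this equation, and provides Gaussian noise with which to integrate by parts. The result is a transport equation, whose velocity is shown in Lemma~\ref{lem:velocity} to have partial sums of order $\log n$.

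\section{Proofs}

We begin with a statement in one dimension. Let $\gamma_\lambda$ be the centred normal density with variance $\lambda$. We use $\|\cdot\|_1$ also for the total variation norm of a signed measure.

\begin{lemma}\label{lem:one}
Let $\lambda\ge1$, and let $\nu$ be a probability measure on $\R$ with variance $s\ge2\lambda$. Suppose that its cumulant generating function $\kappa$ exists on $\{|z|<2\}$, and satisfies $|\kappa''-s|\le s/20$ there. Then
\begin{itemize}
\item[\rm(a)] $\nu*\omega=r*\gamma_\lambda$, for a function $r$ such that $\|r-\nu'\|_1\le Ce^{-c\lambda}$ for some probability measure~$\nu'$;
\item[\rm(b)] there is a signed measure $\tilde\nu$ with $\|\tilde\nu-\nu\|_1\le Ce^{-c\lambda}$, whose Fourier transform equals $\chi\hat\nu$ on $[-\frac34,\frac34]$.
\end{itemize}
\end{lemma}

\begin{proof}
By translation, we may suppose that $\nu$ has mean zero. Put $h(z):=\kappa(z)-\lambda z^2/2$ and $w:=s-\lambda\ge s/2\ge\lambda$, so that $|h''-w|\le w/10$. For real $y$ and $\xi$ with $|y+\iu\xi|<2$, Taylor's formula gives
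\begin{equation}\label{eq:taylor}
 \bigl|h(y+\iu\xi)-h(y)-\iu\xi h'(y)+w\xi^2/2\bigr|\le w\xi^2/20 .
\end{equation}
In particular, $\re h(y+\iu\xi)\le h(y)-9w\xi^2/20$. Define
\[
 r(x):=\frac1{2\pi}\int\chi(\xi)e^{h(\iu\xi)-\iu\xi x}\,d\xi .
\]
Then $r$ is a real Schwartz function, $\int r=1$, $|r|\le1$ and $r*\gamma_\lambda=\nu*\omega$. We claim that
\begin{equation}\label{eq:neg}
 r(x)\ge-Ce^{-w/40}\qquad\text{for all }x\in\R .
\end{equation}
In proving this, we may take $w$ to exceed any given absolute constant.

The range $|\xi|\ge1/4$ contributes at most $Ce^{-w/40}$ to $|r(x)|$. What remains is an integral of the analytic function $e^{h(z)-zx}$ along the segment $[-\iu/4,\iu/4]$. Let $\theta$ minimize the convex function $h(y)-yx$ over $y\in[-1,1]$, and move the segment to $[\theta-\iu/4,\theta+\iu/4]$. Since $h(y)-yx\le0$ for $y$ between $0$ and $\theta$, the two horizontal segments contribute at most $Ce^{-w/40}$. The vertical segment contributes
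\begin{equation}\label{eq:vertical}
 \frac{e^{h(\theta)-\theta x}}{2\pi}\int_{-1/4}^{1/4}e^{h(\theta+\iu\xi)-h(\theta)-\iu\xi x}\,d\xi .
\end{equation}
If $|\theta|<1$, then $h'(\theta)=x$. By \eqref{eq:taylor}, and because $\re e^\zeta\ge2-e^{|\zeta|}$, the real part of the integral in \eqref{eq:vertical} is then at least
\[
 \int_{-1/4}^{1/4}\bigl(2e^{-w\xi^2/2}-e^{-9w\xi^2/20}\bigr)\,d\xi ,
\]
which is positive for large $w$. If $\theta=1$, then $x\ge h'(1)$, and so
\[
 h(1)-x\le h(1)-h'(1)=-\int_0^1yh''(y)\,dy\le-9w/20 .
\]
In this case, \eqref{eq:vertical} has modulus at most $e^{-9w/20}$. The case $\theta=-1$ is symmetric, and \eqref{eq:neg} follows.

Integrating by parts twice gives $|r(x)|\le Cw^2/x^2$. Hence the negative part of $r$ satisfies
\[
 \int r_-\le C\int\min\{e^{-w/40},w^2/x^2\}\,dx\le Cwe^{-w/80}\le Ce^{-c\lambda}.
\]
If $\nu'$ has density $r_+/\int r_+$, then $\|r-\nu'\|_1=2\int r_-$, proving (a).

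For (b), let $\tilde\nu:=\nu-g$, where $\hat g(\xi):=(\chi(\xi/3)-\chi(\xi))\hat\nu(\xi)$. The function $\hat g$ is supported in $\{\frac14\le|\xi|\le\frac32\}$, where $|\hat\nu|+|\hat\nu'|\le Cse^{-s/40}$. The bound on $\|g\|_1$ thus follows from \eqref{eq:L1}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Let $\nu_a$ be the conditional law of $Y_a$, and call $a$ \emph{good} if $s_a\ge2\lambda$. For good $a$, take $r_a$, $\nu_a'$ and $\tilde\nu_a$ from Lemma~\ref{lem:one}; they are given by explicit formulae, and so are $\cG$-measurable. For other $a$, put $\nu_a':=\nu_a$. Let $Y'$ have conditional law $\bigotimes_a\nu_a'$, and let $G$ be independent of $Y'$ and $\cG$. Below, we use the inequality $(1+x)^D-1\le2Dx$, for $0\le Dx\le1$. It is applicable because $\eta\le1$, once $C_0$ is chosen large enough and $c_0$ small enough.

\smallskip
(i) Let $T_1,\dots,T_D$ be i.i.d.\ and independent of everything else, with $T_a/(16m)$ having density proportional to $(\sin x/x)^{2m}$. The characteristic function $\tau$ of $T_a$ vanishes outside $[-\frac18,\frac18]$. Also $\int(\sin x/x)^{2m}dx\ge cm^{-1/2}$, so that $\IP(|T_a|>48m)\le Ce^{-m}$. Put $T_0:=0$ and $W:=(T_a-T_{a-1})_{a=1}^D$. Then
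\begin{equation}\label{eq:jitter}
 \IP(\|W\|_*>48m)\le CDe^{-m}\qquad\text{and}\qquad\E e^{\iu\ip\xi W}=\prod_{a=1}^D\tau(\xi_a-\xi_{a+1}),
\end{equation}
where $\xi_{D+1}:=0$.

Condition on $\cG$, and suppose that all indices are good. We claim that
\begin{equation}\label{eq:gap}
 \Bigl(\bigotimes_a\tilde\nu_a\Bigr)*\law(W)=\Bigl(\bigotimes_a(\nu_a*\omega)\Bigr)*\law(W).
\end{equation}
By Lemma~\ref{lem:one}(b), the Fourier transforms of the two sides agree if $\|\xi\|_\infty\le3/4$. Suppose that $\|\xi\|_\infty>3/4$ and that $\E e^{\iu\ip\xi W}\ne0$. The sequence $\xi_{D+1},\xi_D,\dots,\xi_1$ then starts at $0$ and has steps of size at most $1/8$, so that $\frac12\le|\xi_a|\le\frac34$ for some $a$. The $a$th factor vanishes on both sides, and \eqref{eq:gap} is proved.

By Lemma~\ref{lem:one}, both
\[
 \Bigl\|\bigotimes_a\tilde\nu_a-\bigotimes_a\nu_a\Bigr\|_1\qquad\text{and}\qquad\Bigl\|\bigotimes_a(\nu_a*\omega)-\bigotimes_a(\nu_a'*\gamma_\lambda)\Bigr\|_1
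\]
are at most $(1+Ce^{-cm})^D-1$. By \eqref{eq:S2}, all indices are good with probability at least $1-De^{-m}$. Hence $\|\law(Y+W)-\law(Y^\circ+W)\|_1\le CDe^{-cm}$. Together with \eqref{eq:jitter}, this proves (i).

\smallskip
(ii) Suppose that $|b|\le1$ and $|F|\le1$. Parseval's identity on the torus gives $\sum_\alpha|b_\alpha|^2\le1$. Integrating by parts,
\begin{equation}\label{eq:expand}
 \E[b(\partial)\Pi F(Y)\mid\cG]=\int F(x)\sum_\alpha(-1)^{|\alpha|}b_\alpha\prod_{a=1}^D(\nu_a*\omega)^{(\alpha_a)}(x_a)\,dx ,
\end{equation}
where the series converges absolutely in $L^1$. Write
\[
 (\nu_a*\omega)^{(k)}=g_{a,k}+e_{a,k},\qquad g_{a,k}:=\II[k\le m]\;\nu_a'*\gamma_\lambda^{(k)} .
\]
The functions $\gamma_\lambda^{(k)}/\gamma_\lambda$ are multiples of the Hermite polynomials. They are orthogonal in $L^2(\gamma_\lambda)$, with squared norms $k!/\lambda^k$, and $k!/\lambda^k\le4^{-k}$ for $k\le m$. Convolution with a probability measure does not increase the $L^1$ norm. Thus, for any set $T$ of indices and any coefficients $d_\beta$, the Cauchy--Schwarz inequality gives
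\begin{equation}\label{eq:hermite}
 \Bigl\|\sum_\beta d_\beta\bigotimes_{a\in T}g_{a,\beta_a}\Bigr\|_1\le\Bigl(\sum_\beta|d_\beta|^24^{-|\beta|}\Bigr)^{1/2}.
\end{equation}
If $a$ is good and $k\le m$, then $e_{a,k}=(r_a-\nu_a')*\gamma_\lambda^{(k)}$ has $L^1$ norm at most $Ce^{-cm}2^{-k}$. In all other cases, $\|e_{a,k}\|_1\le C(k+1)2^{-k}$, by \eqref{eq:L1}. Therefore
\[
 \sum_{k\ge0}\|e_{a,k}\|_1\le\eps_a:=Ce^{-cm}+C\,\II[a\text{ is not good}].
\]

Now expand the product in \eqref{eq:expand} according to the set $S$ of indices at which the factor $e_{a,\alpha_a}$ is chosen. For $S\ne\emptyset$, fix $(\alpha_a)_{a\in S}$, apply \eqref{eq:hermite} with $T=S^c$, and then sum over $(\alpha_a)_{a\in S}$. This shows that the contribution from $S$ is at most $\prod_{a\in S}\eps_a$ in modulus. For $S=\emptyset$, the terms with $|\alpha|\le m$ add up to $\E[b^{[m]}(\partial)F(Y^\circ)\mid\cG]$, and the remaining terms contribute at most $2^{-m}$, again by \eqref{eq:hermite}. The difference in (ii) is thus at most
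\[
 2^{-m}+\E\prod_{a=1}^D(1+\eps_a)-1\le2^{-m}+(1+Ce^{-cm}+Ce^{-m})^D-1\le CDe^{-cm},
\]
where the first inequality follows by expanding the product and using \eqref{eq:S2}.
\end{proof}

The next lemma writes a differential operator of high order as a first order operator with random coefficients. There are many ways of doing so. We leave on the test function the derivative that belongs to the finest dyadic scale, and integrate the others by parts.

\begin{lemma}\label{lem:velocity}
Let $D=2^J$, $m\ge J+3$, $\lambda=16m$ and $M>0$. Let $\psi=\psi_3+\dots+\psi_m$, where $\psi_k$ is a homogeneous polynomial of degree $k$ with real coefficients, such that
\begin{equation}\label{eq:psi}
 \|\nabla^2\psi_k(z)\|_\op\le M\lambda k\,(\|z\|_\infty/2)^{k-2},\qquad z\in\IC^D .
\end{equation}
Let $G$ and $G'$ be independent standard Gaussian vectors in $\R^D$. Then there is an $\R^D$-valued polynomial $R=R(G,G')$ such that
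\begin{equation}\label{eq:first-order}
 \E\bigl[\psi(\partial)F(y+\sqrt\lambda\,G)\bigr]=\E\ip R{\nabla F(y+\sqrt\lambda\,G)}\qquad\text{for all }y\in\R^D,\ F\in C_b^\infty,
\end{equation}
and, for an absolute constant $C_1$,
\begin{equation}\label{eq:speed}
 \E\bigl(\|R\|_*-C_1M\lambda\bigr)_+\le CM\lambda D^2e^{-m}.
\end{equation}
\end{lemma}

\begin{proof}
For $0\le j\le J$, let $P_j$ be the orthogonal projection that averages a vector over each of the dyadic intervals of length $2^j$ in $\{1,\dots,D\}$, and let $P_{J+1}:=0$. Put
\[
 Q_j:=P_j-P_{j+1}\qquad\text{and}\qquad P_{j,s}:=P_{j+1}+sQ_j=sQ_j+\sum_{a>j}Q_a,\quad0\le s\le1 .
\]
The $Q_j$ are mutually orthogonal projections, with sum $P_0=\Id$. Define
\[
 B_k(z):=\sum_{j=0}^J\int_0^1Q_j\nabla\psi_k(P_{j,s}z)\,ds,\qquad B:=B_3+\dots+B_m .
\]
Then $\ip z{B(z)}=\sum_j\{\psi(P_jz)-\psi(P_{j+1}z)\}=\psi(z)$. Put
\[
 \zeta:=(G+\iu G')/\sqrt\lambda\qquad\text{and}\qquad R:=\re B(\zeta).
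\]
Since $\E[(G+\iu G')^\alpha\mid G]$ is the Hermite polynomial of index $\alpha$, Gaussian integration by parts gives $\E[p(\partial)F(y+\sqrt\lambda G)]=\E[p(\zeta)F(y+\sqrt\lambda G)]$ for every polynomial $p$. Apply this to the $a$th coordinate of $B$ and to $\partial_aF$, sum over $a$, and take real parts. This proves \eqref{eq:first-order}.

Now $\|R\|_*=\max_u|\ip uR|$, where $u$ ranges over the indicator vectors of the $D$ initial intervals of $\{1,\dots,D\}$. For such $u$, the vector $Q_ju$ has at most $2^{j+1}$ non-zero coordinates, each of modulus at most $1$, so that
\begin{equation}\label{eq:Qu}
 |Q_ju|^2\le2^{j+1}.
\end{equation}
We consider $B_3$ and $B-B_3$ separately.

\smallskip
\emph{The cubic term.} Write $\psi_3(z)=\tau(z,z,z)$, with $\tau$ real, symmetric and trilinear. By \eqref{eq:psi}, $|\tau(x,y,z)|\le M\lambda|x|\,|y|\,\|z\|_\infty$. Expanding $P_{j,s}$, we find that $\ip u{B_3(z)}=\ip z{Hz}$, where the real symmetric matrix $H$ is given by
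\[
 \ip x{Hy}=3\sum_{a,b=0}^J\tau(u_{ab},Q_ax,Q_by),\qquad u_{ab}=u_{ba}=\sum_{j\le\min(a,b)}c_{jab}\,Q_ju ,
\]
with coefficients $c_{jab}\in\{1,\frac12,\frac13\}$. Let $a\le b$. By \eqref{eq:Qu}, $|u_{ab}|\le2^{1+a/2}$, and hence
\[
 |Q_aHQ_by|\le6M\lambda\,2^{a/2}\,\|Q_by\|_\infty .
\]
The range of $Q_b$ has an orthonormal basis of vectors with disjoint supports and with maximum norm at most $2^{-b/2}$. Let $y$ be the sum of these vectors, taken with independent uniform signs. Then $\|y\|_\infty\le2^{-b/2}$, and $\E|Q_aHQ_by|^2$ is the square of the Hilbert--Schmidt norm of $Q_aHQ_b$. Since $H$ is symmetric, it follows that
\[
 \|Q_aHQ_b\|_\op\le\|Q_aHQ_b\|_\HS\le6M\lambda\,2^{-|a-b|/2}\qquad\text{for all }a,b .
\]
Summing over the blocks gives $\|H\|_\op\le CM\lambda$ and $\|H\|_\HS^2\le CM^2\lambda^2(J+1)$. Now
\[
 \re\ip\zeta{H\zeta}=\lambda^{-1}\bigl(\ip G{HG}-\ip{G'}{HG'}\bigr).
\]
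If $h_1,\dots,h_D$ are the eigenvalues of $H$ and $|x|\le c/M$, then
\begin{equation}\label{eq:cubic}
 \E\exp\bigl(x\re\ip u{B_3(\zeta)}\bigr)=\prod_{l=1}^D\bigl(1-4x^2h_l^2/\lambda^2\bigr)^{-1/2}\le e^{J+1}\le e^\lambda .
\end{equation}

\smallskip
\emph{The terms of higher degree.} Define a norm on $\IC^D$ by $N(z):=\max_{j\le J}2^{j/2}\|P_jz\|_\infty$. Then $\|P_{j,s}z\|_\infty\le2^{-j/2}N(z)$. By \eqref{eq:psi} and \eqref{eq:Qu}, the polynomial $\Theta_u(z):=\ip u{B(z)-B_3(z)}$ satisfies
\begin{equation}\label{eq:grad}
 |\nabla\Theta_u(z)|\le M\lambda\sum_{k=4}^mk\sum_{j=0}^J2^{(j+1)/2}\bigl(2^{-j/2}N(z)/2\bigr)^{k-2}\le CM\lambda\max\{1,N(z)\}^m .
\end{equation}
The event $\Omega:=\{N(\zeta)\le1\}$ is a convex set of values of $(G,G')$, on which $\re\Theta_u(\zeta)$ is $CM\sqrt\lambda$-Lipschitz. Both $\Omega$ and the law of $\zeta$ are invariant under multiplication by complex numbers of modulus one, and $\Theta_u(0)=0$; hence $\E[\Theta_u(\zeta)\mid\Omega]=0$. Under a standard Gaussian measure conditioned on a convex set, a centred $L$-Lipschitz function $f$ satisfies $\E e^{xf}\le e^{x^2L^2/2}$. This follows from the Bakry--\'Emery criterion and Herbst's argument; see \citep[Chapter~5]{Ledoux}. Thus, for $|x|\le c/M$,
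\begin{equation}\label{eq:higher}
 \E\bigl[\exp\bigl(x\re\Theta_u(\zeta)\bigr)\bigm|\Omega\bigr]\le e^\lambda .
\end{equation}

Off $\Omega$, \eqref{eq:grad} gives $|\Theta_u(\zeta)|\le CM\lambda\sqrt D\,N(\zeta)^{m+1}$, for every $u$. The variable $N(\zeta)$ is the maximum of fewer than $2D$ random variables distributed as $|\zeta_1|$, and $\E|\zeta_1|^p\le(p/\lambda)^{p/2}$ for $p\ge2$. Since $\lambda=16m$,
\begin{equation}\label{eq:off}
 \E N(\zeta)^{m+1}\le2D\,8^{-(m+1)/2}\le2De^{-m}.
\end{equation}

\smallskip
To conclude, put $U_1:=\max_u|\re\ip u{B_3(\zeta)}|$ and $U_2:=\II_\Omega\max_u|\re\Theta_u(\zeta)|$, so that
\[
 \|R\|_*\le U_1+U_2+CM\lambda\sqrt D\,N(\zeta)^{m+1}.
\]
With $x=c/M$, \eqref{eq:cubic} and \eqref{eq:higher} give $\E e^{xU_i}\le3De^\lambda$, and hence $\E(U_i-2\lambda/x)_+\le3De^{-\lambda}/x$, for $i=1,2$. Together with \eqref{eq:off}, this proves \eqref{eq:speed}.
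\end{proof}

We can now prove the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In Steps 1--3, we show that there is an absolute constant $C_2\ge1$ such that
\begin{equation}\label{eq:each}
 X\text{ and }Z\text{ are }(C_2A^2\delta^{-1}\ell,\ e^{-\ell})\text{-close, for every }\ell\ge\log(2An).
\end{equation}
The coupling here may depend on $\ell$. In Step~4, we deduce that a single coupling satisfies \eqref{eq:main}. We may suppose that $\E X=0$.

\medskip
\emph{Step 1: blocks.} Fix $\ell\ge\log(2An)$. For a large absolute constant $C_3$, put
\[
 m:=\lceil C_3\ell\rceil,\qquad\lambda:=16m,\qquad\eps:=\frac\delta{80A},\qquad L:=\frac{4\lambda}{\eps^2},\qquad M:=40A .
\]
Write $v(I):=\sum_{i\in I}v_i$. If $v(I)\le5L$, then (Z) gives
\[
 \log\E\exp\Bigl(\pm\eps\sum_{i\in I}X_i\Bigr)\le\tfrac52AL\eps^2=10A\lambda ,
\]
and the same is true for $Z$. Hence, for such $I$,
\begin{equation}\label{eq:short}
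 \IP\Bigl(\eps\Bigl|\sum_{i\in I}X_i\Bigr|>11A\lambda\Bigr)+\IP\Bigl(\eps\Bigl|\sum_{i\in I}Z_i\Bigr|>11A\lambda\Bigr)\le4e^{-\lambda}.
\end{equation}
If $V:=v_1+\dots+v_n<2L$, then \eqref{eq:each} follows by applying \eqref{eq:short} to the $n$ initial intervals, with any coupling.

Otherwise, choose $D=2^J$ such that $2L\le V/D<4L$. Divide $\{1,\dots,n\}$ into consecutive intervals $I_1,\dots,I_D$, where, for $a<D$, the interval $I_a$ ends at the first $k$ for which $v_1+\dots+v_k\ge aV/D$. Since $v_i\le1\le L$, we have $L\le v(I_a)\le5L$. Also $D\le n\le e^\ell$. Thus, if $C_3$ is large enough, $m\ge J+3$ and $\eta:=C_0De^{-c_0m}\le1$. Define
\[
 Y_a:=\eps\sum_{i\in I_a}X_i,\qquad1\le a\le D .
\]

The vector $Y$ satisfies the hypotheses of Lemma~\ref{lem:smooth}. Indeed, \eqref{eq:C2} and Schwarz's lemma give $|\kappa_i''(z)-s_i|\le2As_i|z|/\delta\le s_i/20$ for $|z|<2\eps$, which implies \eqref{eq:S1}. The conditional variance of $Y_a$ is less than $2\lambda$ exactly when $\sum_{i\in I_a}s_i<L/2$. By \eqref{eq:C1} and Markov's inequality, this happens for all $a\in S$ with probability at most $e^{-L|S|/2}\le e^{-m|S|}$, which is \eqref{eq:S2}.

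By \eqref{eq:C1} and Jensen's inequality, $\E s_i\ge v_i$. Hence
\begin{equation}\label{eq:cov}
 \Cov(X)\ge\E\Cov(X\mid\cG)\ge\diag(v_i),\qquad\text{and so}\qquad\Cov(Y)\ge4\lambda\,\Id .
\end{equation}

Finally, the cumulant generating function $\Phi$ of $Y$ exists on $\ID_2$. Applying (Z) to the real and imaginary parts of its Hessian gives $\|\nabla^2\Phi\|_\op\le10AL\eps^2=M\lambda$ there, and hence $|\Phi|\le2M\lambda D$. Let $\Phi=\sum_{k\ge2}\Phi_k$ be its expansion in homogeneous polynomials, which have real coefficients. By Cauchy's inequalities, for all $z\in\IC^D$,
\begin{equation}\label{eq:cauchy}
 |\Phi_k(z)|\le2M\lambda D\,(\|z\|_\infty/2)^k\qquad\text{and}\qquad\|\nabla^2\Phi_k(z)\|_\op\le M\lambda\,(\|z\|_\infty/2)^{k-2}.
\end{equation}

\medskip
\emph{Step 2: interpolation.} By \eqref{eq:cov}, a centred Gaussian vector with the same covariance as $Y$ can be written as $Z'+\sqrt{2\lambda}\,G''$, with $Z'$ and $G''$ independent and $G''$ standard Gaussian. Take both to be independent of $Y$ and $\cG$, and put
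\[
 Y(t):=\sqrt{1-t}\;Y+\sqrt t\,\bigl(Z'+\sqrt{2\lambda}\,G''\bigr),\qquad0\le t\le1 .
\]
Given $\cG$ and $Z'$, the coordinates of $Y(t)$ are independent, with variances $(1-t)\Var(Y_a\mid\cG)+2t\lambda$. They inherit \eqref{eq:S1} and \eqref{eq:S2} from $Y$. Let $Y^\circ(t)$ be the vector that Lemma~\ref{lem:smooth} associates with $Y(t)$. No relation is needed between these vectors for different values of~$t$.

The cumulant generating function of $Y(t)$ is $\Phi_2+\sum_{k\ge3}(1-t)^{k/2}\Phi_k$. Its derivative with respect to $t$ is
\[
 \Psi_t:=-\sum_{k\ge3}\frac k2(1-t)^{k/2-1}\Phi_k .
\]
By \eqref{eq:cauchy}, $|\Psi_t|\le M\lambda D$ on $\ID_1$, and $\Psi_t^{[m]}$ satisfies the hypotheses of Lemma~\ref{lem:velocity}. Let $R_t$ be the polynomial given by that lemma.

The function $q_t:=\law(Y(t))*\omega^{\otimes D}$ has a smooth Fourier transform, supported in $[-\frac12,\frac12]^D$, and $\partial_t\hat q_t(\xi)=\Psi_t(\iu\xi)\hat q_t(\xi)$. On this cube, the series above converge uniformly, together with all their derivatives in $\xi$. Hence $t\mapsto q_t$ is continuously differentiable as a map into the Schwartz space, with $\partial_tq_t=\Psi_t(-\partial)q_t$. Since $\E[\Pi F(Y(t))]=\int Fq_t$, this gives the exact identity
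\begin{equation}\label{eq:stein}
 \frac d{dt}\E[\Pi F(Y(t))]=\E[\Psi_t(\partial)\Pi F(Y(t))],\qquad F\in C_b^\infty .
\end{equation}

\medskip
\emph{Step 3: transport.} Let $K\subseteq\R^D$ be closed and non-empty. Let $\varrho$ be the convolution of the $\|\cdot\|_*$-distance from $K$ with a smooth probability density supported in $\{\|x\|_*\le\frac12\}$. Then $\varrho$ differs from that distance by at most $\frac12$, its derivatives of each positive order are bounded, and $|\ip x{\nabla\varrho}|\le\|x\|_*$. Let $g$ be a smooth non-increasing function with $|g'|\le1$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[\frac52,\infty)$. With $\theta:=C_1M\lambda$, define
\[
 F_t:=g(\varrho-\theta t)\qquad\text{and}\qquad\cE(t):=\E[\Pi F_t(Y(t))].
\]
Then $F_0\ge\II_K$, $F_1\le\II_{K^{\theta+3}}$ and $|\partial_tF_t|\le\theta$. Moreover, for every $x\in\R^D$,
\begin{equation}\label{eq:HJ}
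 \partial_tF_t+\ip x{\nabla F_t}\ge|g'(\varrho-\theta t)|\,(\theta-\|x\|_*)\ge-(\|x\|_*-\theta)_+ .
\end{equation}
We now use, in turn, \eqref{eq:stein}; Lemma~\ref{lem:smooth}(ii), with $b=1$ and with $b=\Psi_t$; \eqref{eq:first-order}, applied to the Gaussian component of $Y^\circ(t)$; and \eqref{eq:HJ} together with \eqref{eq:speed}. This gives
\begin{align*}
 \cE'(t)&=\E[\Pi(\partial_tF_t)(Y(t))]+\E[\Psi_t(\partial)\Pi F_t(Y(t))]\\
 &\ge\E\bigl[\partial_tF_t(Y^\circ(t))+\Psi_t^{[m]}(\partial)F_t(Y^\circ(t))\bigr]-(\theta+M\lambda D)\eta\\
 &=\E\bigl[\partial_tF_t(Y^\circ(t))+\ip{R_t}{\nabla F_t(Y^\circ(t))}\bigr]-(\theta+M\lambda D)\eta\\
 &\ge-CAmD^2e^{-cm}.
\end{align*}
Integrating over $t$, and using Lemma~\ref{lem:smooth}(ii) with $b=1$ at the two endpoints, we obtain
\[
 \IP(Y^\circ(0)\in K)\le\IP(Y^\circ(1)\in K^{\theta+3})+CAmD^2e^{-cm}.
\]
Combining this with Lemma~\ref{lem:smooth}(i) for $t=0$ and $t=1$ shows that $Y$ and $Y(1)$ are $(CAm,\,CAmD^2e^{-cm})$-close.

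Now $Y(1)$ has the same law as $(\eps\sum_{i\in I_a}Z_i)_{a=1}^D$. Using regular conditional distributions, extend the coupling of $Y$ and $Y(1)$ to a coupling of $X$ and $Z$. Each initial interval of $\{1,\dots,n\}$ consists of an initial run of complete blocks and of a remainder $I$ with $v(I)\le5L$. By \eqref{eq:short},
\[
 \IP\bigl(\eps\|X-Z\|_*>CAm\bigr)\le CAmD^2e^{-cm}+4ne^{-\lambda}.
\]
Since $AD^2\le e^{2\ell}$ and $\ell\ge\log2$, the right side is at most $e^{-\ell}$ if $C_3$ is large enough. This proves \eqref{eq:each}.

\medskip
\emph{Step 4: a single coupling.} Put $\Theta:=C_2A^2/\delta\ge1$. By (Z), every partial sum of $Z$ has variance at most $An$. Let $h:=(An)^{-1/2}$, and let $\mathcal N$ be the standard normal distribution function. The Gaussian isoperimetric inequality \citep[Chapter~2]{Ledoux} shows that, if $E$ is closed and $\IP(Z\in E)\ge p\in(0,1)$, then
\begin{equation}\label{eq:iso}
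 \IP(Z\in E^1)\ge\mathcal N\bigl(\mathcal N^{-1}(p)+h\bigr)\ge p+\tfrac12hp(1-p);
\end{equation}
the second inequality holds because $\mathcal N'\ge\mathcal N(1-\mathcal N)$ and $h\le1$.

For $u\in(0,1)$, define $\ell(u)$ by $e^{-\ell(u)}=u(1-u)/(8An)$. Suppose that $K$ is closed and that $\IP(X\in K)\ge u$. By \eqref{eq:each}, $\IP(Z\in K^{\Theta\ell(u)})\ge p:=u-e^{-\ell(u)}$. Since $\frac12hp(1-p)\ge\frac14hu(1-u)\ge e^{-\ell(u)}$ and $\Theta\ell(u)\ge1$, it follows from \eqref{eq:iso} that
\begin{equation}\label{eq:absorb}
 \IP\bigl(Z\in K^{2\Theta\ell(u)}\bigr)\ge u .
\end{equation}

By Kantorovich duality \citep[Theorem~5.10]{Villani}, the minimum of $\E\exp(\|X-Z\|_*/4\Theta)$ over all couplings is attained, and equals the supremum of $\E f(X)-\E g(Z)$ over bounded continuous functions $f$ and $g$ such that
\[
 f(x)-g(z)\le\exp(\|x-z\|_*/4\Theta)\qquad\text{for all }x,z\in\R^n .
\]
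For such a pair, let $f^*(u):=\max\{y\colon\IP(f(X)\ge y)\ge u\}$, and define $g^*(u)$ from $g(Z)$ in the same way. If $K:=\{f\ge f^*(u)\}$, then $g\ge f^*(u)-e^{\ell(u)/2}$ on $K^{2\Theta\ell(u)}$. Hence $g^*(u)\ge f^*(u)-e^{\ell(u)/2}$, by \eqref{eq:absorb}, and
\[
 \E f(X)-\E g(Z)=\int_0^1\bigl(f^*(u)-g^*(u)\bigr)\,du\le\int_0^1\sqrt{\frac{8An}{u(1-u)}}\,du=\pi\sqrt{8An}\le9\sqrt{An}.
\]
This proves \eqref{eq:main}, and the tail bound follows from Markov's inequality.
\end{proof}

It remains to prove the corollary and the two lemmas used in the examples.

\begin{proof}[Proof of Corollary~\ref{cor:LP}]
The uniform distance between $S_X$ and $S_Z$ is $n^{-1/2}\|X-Z\|_*$. The upper bound for $\dlp$ follows from the tail bound in Theorem~\ref{thm:main} with $x=\log n$, and that for $\dbw$ follows from \eqref{eq:main} and Jensen's inequality.

For the lower bounds, use \eqref{eq:cov} to write $Z=Z'+\sqrt v\,G$, with $G$ standard Gaussian and independent of $Z'$. Let $k:=\lfloor\frac v8\log n\rfloor$, and take $\lfloor n/k\rfloor$ disjoint intervals of length $k$. Given $Z'$, the sums of $Z$ over these intervals are independent normal variables with variance $vk$. Each of them exceeds $2k$ in modulus with probability at least $ce^{-4k/v}\ge cn^{-1/2}$. Thus, for large $n$, with probability at least $\frac12$ one of them does so, and then $\|x-Z\|_*>k/2$ for every $x\in[-1,1]^n$. It follows that $S_Z$ is at distance more than $k/(2\sqrt n)$ from the support $K$ of $S_X$, with probability at least $\frac12$. The bounds are obtained by using this set $K$ in $\dlp$, and the functional $\min\{1,\mathrm{dist}(\cdot,K)\}$ in $\dbw$.
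\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:zeros}]
For $z\in\ID_{\delta_0/4}$, the functions $w_i:=e^{z_if_i}$ satisfy $|w_i-1|\le\delta_0/2$, so that $\phi$ exists on $\ID_{\delta_0/4}$. If a single $w_i$ is replaced by $(1+xf_i)w_i$, where $x\in\IC$ and $|x|\le\delta_0/3$, then \eqref{eq:zeros} still applies, and the expectation is multiplied by $1+x\,\partial_i\phi(z)$. This factor cannot vanish, and so $|\partial_i\phi(z)|\le3/\delta_0$.

Now let $z\in\ID_{\delta_0/8}$. Apply Cauchy's inequality to $x\mapsto\partial_i\phi(z+xy)$, for a suitable $y$ with coordinates of modulus one. This gives $\sum_j|\partial_i\partial_j\phi(z)|\le24/\delta_0^2$. Since the Hessian is symmetric and $|u_iu_j|\le\frac12(u_i^2+u_j^2)$, it follows that $|\ip u{\nabla^2\phi(z)u}|\le24|u|^2/\delta_0^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:markov}]
Mark each vertex with probability $\frac12$, independently of the other vertices and of $\sigma$. Let $I_0$ be the set of marked vertices that have no marked neighbour, and let $\cG$ be generated by the marks and by the spins outside $I_0$. Then the $X_i$ are independent given $\cG$, and $s_i=t_i\,\II[i\in I_0]\in[0,1]$ depends only on the marks and spins within distance $1$ of $i$. Given the marks and spins at distance at least $2$ from $i$, the mean of $s_i$ is at least $2^{-\Delta-1}q$, and so the mean of $e^{-s_i}$ is at most $1-2^{-\Delta-2}q$.

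Any set $I$ contains at least $|I|/(\Delta^2+1)$ vertices at pairwise distance at least $3$. Conditioning for each of these in turn gives \eqref{eq:C1}. Condition \eqref{eq:C2} holds by Remark~\ref{rem:main}(ii).
\end{proof}

\appendix
\section{Condition (Z) alone is not sufficient}\label{app}

Let $g_{aj}$, $1\le a\le p$, $1\le j\le p^2$, be independent standard normal variables, and put $V_a:=p^{-1}\sum_jg_{aj}$. Let $X$ consist first of the $g_{aj}$, in lexicographic order, and then, for each $a$, of $p^2$ copies of $(V_a^2-1)/p^2$. Thus $n=2p^3$. Let $\bar z_a$ be the average of the arguments $z_{aj}$ attached to the $g_{aj}$, and let $x_a$ be the average of those attached to the copies of $(V_a^2-1)/p^2$. Then
\[
 \phi=\sum_{a=1}^p\Bigl\{\frac12\sum_jz_{aj}^2+\frac{p^2\bar z_a^2x_a}{1-2x_a}-x_a-\frac12\log(1-2x_a)\Bigr\}.
\]
The first partial derivatives of $\phi$ are bounded on $\ID_{1/4}$ by an absolute constant. As in the proof of Lemma~\ref{lem:zeros}, (Z) therefore holds with $v_i=1$, $\delta=1/8$ and an absolute constant $A$.

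The sum of the second half of $X$ is $U:=\sum_a(V_a^2-1)$. Let $V_a'$ and $U'$ be the linear functionals of $Z$ that correspond to $V_a$ and $U$. They are independent and normal, with variances $1$ and $2p$ respectively. In any coupling, on the event $\{\|X-Z\|_*\le\theta\}$, we have $|V_a-V_a'|\le2\theta/p$ and $|U-U'|\le2\theta$, and hence
\[
 \Bigl|U'-\sum_a\bigl((V_a')^2-1\bigr)\Bigr|\le2\theta+\frac{4\theta}p\sum_a|V_a'|+\frac{4\theta^2}p .
\]
Conditioning on $V_1',\dots,V_p'$ shows that this inequality has probability at most $C(\theta+\theta^2/p)/\sqrt p$. Thus $\IP(\|X-Z\|_*\le\theta)\to0$ whenever $\theta=o(n^{1/6})$.

\begin{thebibliography}{99}
\small

\bibitem[Balan(2005)]{Balan} R.~M. Balan. A strong invariance principle for associated random fields. \emph{Ann. Probab.} 33, 823--840, 2005.

\bibitem[Barbour(1986)]{Barbour86} A.~D. Barbour. Asymptotic expansions based on smooth functions in the central limit theorem. \emph{Probab. Theory Related Fields} 72, 289--303, 1986.

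\bibitem[Barbour(1990)]{Barbour90} A.~D. Barbour. Stein's method for diffusion approximations. \emph{Probab. Theory Related Fields} 84, 297--322, 1990.

\bibitem[Barbour and Janson(2009)]{BJ} A.~D. Barbour and S.~Janson. A functional combinatorial central limit theorem. \emph{Electron. J. Probab.} 14, 2352--2370, 2009.

\bibitem[Barbour, Ross and Zheng(2024)]{BRZ} A.~D. Barbour, N.~Ross and G.~Zheng. Stein's method, smoothing and functional approximation. \emph{Electron. J. Probab.} 29, 2024.

\bibitem[Barvinok(2016)]{Barvinok} A.~Barvinok. Computing the permanent of (some) complex matrices. \emph{Found. Comput. Math.} 16, 329--342, 2016.

\bibitem[Berkes, Liu and Wu(2014)]{BLW} I.~Berkes, W.~Liu and W.~B. Wu. Koml\'os--Major--Tusn\'ady approximation under dependence. \emph{Ann. Probab.} 42, 794--817, 2014.

\bibitem[Berkes and Morrow(1981)]{BM} I.~Berkes and G.~J. Morrow. Strong invariance principles for mixing random fields. \emph{Z. Wahrsch. Verw. Gebiete} 57, 15--37, 1981.

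\bibitem[Bhattacharjee and Goldstein(2016)]{BG} C.~Bhattacharjee and L.~Goldstein. On strong embeddings by Stein's method. \emph{Electron. J. Probab.} 21, 2016.

\bibitem[Bonis(2020)]{Bonis} T.~Bonis. Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields} 178, 827--860, 2020.

\bibitem[Bonnerjee and Karmakar(2026)]{BK} S.~Bonnerjee and S.~Karmakar. Strong approximations for dependent random fields. arXiv:2610.38202, 2026.

\bibitem[Chatterjee(2012)]{Chatterjee} S.~Chatterjee. A new approach to strong embeddings. \emph{Probab. Theory Related Fields} 152, 231--264, 2012.

\bibitem[Chen, Liu and Vigoda(2021)]{CLV} Z.~Chen, K.~Liu and E.~Vigoda. Spectral independence via stability with applications to Holant-type problems. In \emph{Proc. 62nd IEEE Symposium on Foundations of Computer Science}, 2021.

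\bibitem[Coutin and Decreusefond(2020)]{CD} L.~Coutin and L.~Decreusefond. Donsker's theorem in Wasserstein-1 distance. \emph{Electron. Commun. Probab.} 25, 2020.

\bibitem[Coutin, Darou Kebe and Decreusefond(2026)]{CKD} L.~Coutin, S.~Darou Kebe and L.~Decreusefond. Stein's functional method for weakly dependent random variables. arXiv:2609.24704, 2026.

\bibitem[Dinh et~al.(2021)]{DGTT} T.-C. Dinh, S.~Ghosh, H.-S. Tran and M.-H. Tran. Gaussian fluctuations for spin systems and point processes: near-optimal rates via quantitative Marcinkiewicz's theorem. arXiv:2107.08469, 2021.

\bibitem[D\"obler and Kasprzak(2021)]{DK} C.~D\"obler and M.~J. Kasprzak. Stein's method of exchangeable pairs in multivariate functional approximations. \emph{Electron. J. Probab.} 26, 2021.

\bibitem[Dobrushin and Tirozzi(1977)]{DT} R.~L. Dobrushin and B.~Tirozzi. The central limit theorem and the problem of equivalence of ensembles. \emph{Comm. Math. Phys.} 54, 173--192, 1977.

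\bibitem[Iagolnitzer and Souillard(1979)]{IS} D.~Iagolnitzer and B.~Souillard. Lee--Yang theory and normal fluctuations. \emph{Phys. Rev. B} 19, 1515--1518, 1979.

\bibitem[Koml\'os et~al.(1975, 1976)]{KMT} J.~Koml\'os, P.~Major and G.~Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF, I and II. \emph{Z. Wahrsch. Verw. Gebiete} 32, 111--131, 1975, and 34, 33--58, 1976.

\bibitem[Lebowitz et~al.(2016)]{LPRS} J.~L. Lebowitz, B.~Pittel, D.~Ruelle and E.~R. Speer. Central limit theorems, Lee--Yang zeros, and graph-counting polynomials. \emph{J. Combin. Theory Ser. A} 141, 147--183, 2016.

\bibitem[Ledoux(2001)]{Ledoux} M.~Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.

\bibitem[Ledoux, Nourdin and Peccati(2015)]{LNP} M.~Ledoux, I.~Nourdin and G.~Peccati. Stein's method, logarithmic Sobolev and transport inequalities. \emph{Geom. Funct. Anal.} 25, 256--306, 2015.

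\bibitem[Lee and Yang(1952)]{LY} T.~D. Lee and C.~N. Yang. Statistical theory of equations of state and phase transitions. II. Lattice gas and Ising model. \emph{Phys. Rev.} 87, 410--419, 1952.

\bibitem[Merlev\`ede and Rio(2015)]{MR} F.~Merlev\`ede and E.~Rio. Strong approximation for additive functionals of geometrically ergodic Markov chains. \emph{Electron. J. Probab.} 20, 2015.

\bibitem[Michelen and Sahasrabudhe(2019)]{MS} M.~Michelen and J.~Sahasrabudhe. Central limit theorems and the geometry of polynomials. arXiv:1908.09020, 2019.

\bibitem[Otto and Villani(2000)]{OV} F.~Otto and C.~Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173, 361--400, 2000.

\bibitem[Peters and Regts(2019)]{PR} H.~Peters and G.~Regts. On a conjecture of Sokal concerning roots of the independence polynomial. \emph{Michigan Math. J.} 68, 33--55, 2019.

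\bibitem[Sakhanenko(1984)]{Sakhanenko} A.~I. Sakhanenko. Rate of convergence in the invariance principle for variables with exponential moments that are not identically distributed (in Russian). \emph{Trudy Inst. Mat. (Novosibirsk)} 3, 1984.

\bibitem[Stein(1972)]{Stein} C.~Stein. A bound for the error in the normal approximation to the distribution of a sum of dependent random variables. In \emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, Vol.~II, 583--602, 1972.

\bibitem[Strassen(1965)]{Strassen} V.~Strassen. The existence of probability measures with given marginals. \emph{Ann. Math. Statist.} 36, 423--439, 1965.

\bibitem[Villani(2009)]{Villani} C.~Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.

\bibitem[Zaitsev(1986)]{Zaitsev} A.~Yu. Zaitsev. Estimates of the L\'evy--Prokhorov distance in the multivariate central limit theorem for random variables with finite exponential moments. \emph{Theory Probab. Appl.} 31, 203--220, 1986.

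\end{thebibliography}

\end{document}
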